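\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\lc}{\lesssim}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Bochner--Riesz means on smooth domains]{Bochner--Riesz means on smooth domains: The critical index in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Bochner--Riesz means for the Dirichlet and Neumann Laplacians on bounded smooth domains in $\R^n$, $n\ge3$. We prove that $L^p$ summability on all such domains requires an order of at least $\frac{3n-2}{6}|\frac1p-\frac12|$. Together with known results this determines the critical index for every $p$. In particular, the sharp Bochner--Riesz and local smoothing estimates on closed manifolds fail on domains when $\frac{2(n+1)}{n-1}\le p<\frac{6n+4}{3n-4}$.
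\end{abstract}

\maketitle

\section{Introduction}

In this paper we find the order of Riesz summation that is needed for eigenfunction expansions to converge in $L^p$ on all smooth domains of dimension $n\ge3$. Let $\Omega\subset\R^n$ be a bounded domain with $C^\infty$ boundary, and let $L=-\Delta$ with Dirichlet or Neumann boundary conditions. The Bochner--Riesz means of order $\delta\ge0$ are $S^\delta_R=(1-R^{-2}L)^\delta_+$. We ask for which $p$ and $\delta$ one has
\begin{equation}\label{eq:BR}
\sup_{R>0}\|S^\delta_R\|_{L^p(\Omega)\to L^p(\Omega)}<\infty .
\end{equation}
Set
\[
\kappa(p)=\big|\tfrac1p-\tfrac12\big|,\qquad \delta(p)=\max\{n\kappa(p)-\tfrac12,\,0\}.
\]
By transplantation to $\R^n$, the condition $\delta\ge\delta(p)$ is necessary on every domain \cite{Mitjagin,KST}.

On closed manifolds Sogge \cite{Sogge87} proved that $\delta>\delta(p)$ is sufficient in the Stein--Tomas range $\max\{p,p'\}\ge\frac{2(n+1)}{n-1}$. The optimal range of $\delta$ for the class of all closed manifolds was recently found for every $p$ in \cite{Closed1}; see also \cite{Closed2}. For manifolds with boundary, Sogge \cite{Sogge02} obtained the sharp result for $p=1,\infty$, and showed that $\delta>\delta(p)$ suffices whenever the corresponding estimate for spectral clusters holds. Grieser \cite{Grieser} had observed that whispering gallery modes limit the range of such estimates. These modes concentrate on sets of measure $\la^{-\gamma}$ at frequency $\la$, and they lead to the exponents
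\[
\gamma=\frac{n-2}2+\frac23=\frac{3n-2}{6},\qquad
\sigma(p)=\max\{\gamma\kappa(p),\ n\kappa(p)-\tfrac12\}.
\]
For $p>2$ we have $\sigma(p)=\delta(p)$ exactly when $p\ge p_n:=\frac{6n+4}{3n-4}$. Smith and Sogge \cite{SmithSogge} proposed the bound
\begin{equation}\label{eq:cluster}
\big\|\mathbf 1_{[\la,\la+1]}(\sqrt L)\big\|_{L^2\to L^q}\lc\la^{\sigma(q)},\qquad \la\ge1,\quad 2\le q\le\infty,
\end{equation}
and proved it for $q\ge5$ if $n=3$ and for $q\ge4$ if $n\ge4$. The full range is established in the recent preprint \cite{Clusters}.

These results settle \eqref{eq:BR}, up to the endpoint, for $\max\{p,p'\}\ge p_n$. They leave open whether the loss in \eqref{eq:cluster} for $q<p_n$ affects the Bochner--Riesz means. A whispering gallery mode is not by itself a counterexample, since its $L^p$ norm appears on both sides of the inequality. We show that the entire loss does occur.

\begin{thm}\label{thm:main}
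Let $n\ge3$ and impose either boundary condition.

(i) If $1\le p\le\infty$ and $\delta>\sigma(p)$, then \eqref{eq:BR} holds on every bounded smooth domain in $\R^n$.

(ii) For every $\eps>0$ there is a bounded smooth domain $\Omega\subset\R^n$ such that, for all $1\le p\le\infty$, \eqref{eq:BR} fails when $0\le\delta<\sigma(p)-\eps$.
\end{thm}

Thus $\sigma(p)$ is the critical index for the class of smooth domains. Part (i) is a consequence of \cite{Sogge02} and \cite{Clusters}. The new result is part (ii), and its proof does not use \eqref{eq:cluster}. As far as we know, no necessary condition stronger than the Euclidean one was available in the Stein--Tomas range. For instance, when $n=3$ and $p=4$, every order $\delta>1/4$ suffices on closed manifolds, while the threshold for domains is $7/24$.

Our examples use wave propagation only for a bounded time, so they also apply to local smoothing.

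\begin{thm}\label{thm:wave}
The domain in Theorem \ref{thm:main} (ii) can be chosen with the following additional property. If $2<p<\infty$, $\nu\ge0$ and
\begin{equation}\label{eq:LS}
\big\|\cos(t\sqrt L)(1+L)^{-\nu/2}f\big\|_{L^p([0,1]\times\Omega)}\lc\|f\|_{L^p(\Omega)},
\end{equation}
then $\nu\ge\gamma\kappa(p)-\eps$.
\end{thm}

On closed manifolds, Beltran, Hickman and Sogge \cite{BHS} proved \eqref{eq:LS} for $\nu>\delta(p)$ and $p\ge\frac{2(n+1)}{n-1}$. By Theorem \ref{thm:wave}, this does not extend to domains for any $p<p_n$.

As in the examples of Minicozzi and Sogge \cite{MinicozziSogge}, we design a geometry which compresses a wave that is initially spread out. The mechanism here comes from the boundary, and it is easiest to describe in reverse. At an inflection of the boundary a whispering gallery wave can detach and continue as a narrow beam. This was studied by Popov \cite{Popov}, Babich and Smyshlyaev \cite{BabichSmyshlyaev}, and Smyshlyaev and Kamotski \cite{SmyshlyaevKamotski}. The beam has width about $\la^{-2/5}$ in one transversal direction and $\la^{-1/2}$ in the other $n-2$. To reach the exponent $\gamma$, all of these widths must be raised almost to one, without losing energy or creating caustics.

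For this we use the square root singularity of the billiard map at a tangent ray, familiar from \cite{Sinai,Melrose}. A nearly glancing reflection in a parabolic cylinder replaces one width by its square root and preserves the others. The main point is to find a class of anisotropic beams that is stable under such reflections, so that they can be repeated in every direction.

\subsection*{Further remarks}
The proof of Theorem \ref{thm:main} (i) applies to compact Riemannian manifolds with boundary, so $\sigma(p)$ is also the critical index for that class. We do not decide what happens at $\delta=\sigma(p)$, or whether one domain can serve for all $\eps$. We also do not claim that the condition in Theorem \ref{thm:wave} is sufficient.

\subsection*{Summary of the paper}
\begin{itemize}
\item[--] In \S\ref{sec:prelim} we derive Theorem \ref{thm:main} (i) and define the domains.
\item[--] In \S\ref{sec:beams} we introduce beams and state the reflection result, Proposition \ref{prop:refl}.
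\item[--] In \S\ref{sec:infl} a beam is continued through the inflection into the whispering gallery.
\item[--] \S\ref{sec:refl} gives the proof of Proposition \ref{prop:refl}.
\item[--] In \S\ref{sec:nec} the pieces are joined to prove Theorem \ref{thm:main} (ii) and Theorem \ref{thm:wave}.
\end{itemize}

\subsection*{Notation}
We put $d=n-1$ and write $x=(x_0,x')$, where $x'=(x_1,\dots,x_d)=(x_1,z)$. The unit vector in the $x_0$ direction is $e_0$. For small $\xi=(\xi_1,\zeta)\in\R^d$ we set $\xi_0=(1-|\xi|^2)^{1/2}$. The expression $Bu$ stands for the boundary value of $u$ in the Dirichlet case and for its normal derivative in the Neumann case. The parameter $\la$ is large, implicit constants do not depend on it, and $o(\cdot)$ refers to $\la\to\infty$. A function is \emph{negligible} on a set if it and each of its derivatives are $O(\la^{-M})$ there for every $M$, uniformly for bounded $x$.

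\section{Preliminaries}\label{sec:prelim}

\subsection{Proof of Theorem \ref{thm:main} (i)}
Let $q>p_n$. By \cite{Clusters}, the estimate \eqref{eq:cluster} holds for both boundary conditions, with exponent $\sigma(q)=\delta(q)$. By \cite[Proposition 3.1]{Sogge02}, a cluster estimate with exponent $\delta(q)$ implies \eqref{eq:BR} for $p\in\{q,q'\}$ and $\delta>\delta(q)$. That proposition is stated for the Dirichlet problem, but its proof needs only finite propagation speed; see \cite[Theorem B]{COSY} for an abstract version.

Now let $\max\{p,p'\}\le p_n$. Analytic interpolation with the trivial $L^2$ bound, as in \cite[Chapter VII]{SteinWeiss}, gives \eqref{eq:BR} for $\delta>\delta(q)\kappa(p)/\kappa(q)$. As $q$ decreases to $p_n$, this number tends to $\gamma\kappa(p)$. \qed

\subsection{The domain}\label{sec:domain}
In the $(x_0,x_1)$ plane consider the curve
\[
\Gamma(s)=(\Gamma_0(s),\Gamma_1(s))=\int_0^s\big(\cos\tfrac{t^2}2,\,-\sin\tfrac{t^2}2\big)\,dt,\qquad |s|\le\tfrac32 .
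\]
It has an inflection at the origin. It is part of the graph $x_1=G(x_0)$ of a function $G\in C^\infty(\R)$, which we take to be negative on $(0,\infty)$. For a small fixed $y_0>0$ we use coordinates $(s,y,z)$ defined by
\[
(x_0,x_1)=\Gamma(s)+y\big(\sin\tfrac{s^2}2,\,\cos\tfrac{s^2}2\big),\qquad |y|\le y_0 .
\]
The side $x_1>G(x_0)$ is given by $y>0$, and the Euclidean metric is $J^2ds^2+dy^2+|dz|^2$ with $J=1+sy$. Moreover
\begin{equation}\label{eq:fermi}
x_0=s+O(|s|^5+s^2|y|),\qquad x_1=y-\tfrac16s^3+O(|s|^7+s^4|y|).
\end{equation}

Fix an integer $k\ge1$ and put $N=kd$. For $j=ld+i$ with $0\le l<k$ and $1\le i\le d$, define
\[
O_j=\{x:(-1)^lx_i>\tfrac12(x_0-j)^2\},
\]
and let
\[
\Omega_0=\{x:x_1>G(x_0)\}\setminus\bigcup_{j=1}^N\overline{O_j}.
\]
Let $\cC$ be the union of the arc $\cC_-=\{(\Gamma(s),0):-1\le s\le0\}$ and the segment $[0,N+1]e_0$. It meets the hypersurface $x_1=G(x_0)$ only along $\cC_-$, and it meets $\overline{O_j}$ only at $je_0$. Hence $\partial\Omega_0$ is smooth near $\cC$.

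We let $\Omega$ be any bounded smooth domain that agrees with $\Omega_0$ in a neighborhood $V$ of $\cC$. To obtain one, take a smooth defining function $g$ for $\Omega_0$ near $\cC$, positive in $\Omega_0$, and a cutoff $0\le\chi\le1$ supported close to $\cC$ and equal to $1$ near $\cC$. By Sard's theorem, $\{\chi g>t(1-\chi)\}$ has smooth boundary for almost every $t>0$. Take the component adjacent to $\cC$. We shrink $V$ whenever necessary, independently of $\la$.

\subsection{A parameter along $\cC$}\label{sec:ell}
The signed arclength $\ell$ on $\cC$ equals $s$ on $\cC_-$ and $x_0$ on the segment. We extend it to a $C^2$ function on $V$ whose normal derivative vanishes on $V\cap\partial\Omega$.

Near $\cC_-$ let $\ell=s$ for $s\le0$, and let
\[
\ell=\Gamma_0(s)-\Gamma_1(s)\tan\tfrac{s^2}2=s+O(s^5)\qquad\text{for } s\ge0 .
\]
The last expression is the value of $x_0$ at which the normal through $\Gamma(s)$ crosses the axis. Near $je_0$, with $j=ld+i$ as above, let $\ell=j+(x_0-j)\exp((-1)^lx_i)$. Its gradient is tangent to $\partial O_j$. Near the other points of $\cC$, which are interior to $\Omega$, use $x_0$. A partition of unity which leaves these definitions unchanged near $\cC\cap\partial\Omega$ gives the extension.

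\section{Basic estimates for beams}\label{sec:beams}

An \emph{aperture} is a vector $\theta=(\theta_1,\dots,\theta_d)$ in which each $\theta_i$ is a nonzero real constant times $\la^{-\alpha_i}$, with $0<\alpha_i<1/2$. Put $\Theta=|\theta_1\cdots\theta_d|$ and write $\xi_i=\theta_i\om_i$. A \emph{beam} of aperture $\theta$ is a family of functions
\begin{equation}\label{eq:beam}
\begin{gathered}
u(x)=\la^{d/2}\Theta^{-1/2}\int_{\R^d}e^{i\la\Phi(x,\xi)}a(\om)\,d\xi,\\
\Phi(x,\xi)=x_0\xi_0+x'\cdot\xi-\psi(\xi),
\end{gathered}
\end{equation}
subject to two conditions. First, the amplitude $a$ may depend on $\la$, but it is bounded in $C^\infty$ and supported in a fixed compact subset of $(1,2)^d$. Second, $\psi$ is real, smooth near $0$, independent of $\la$, and
\begin{equation}\label{eq:adm}
\partial_i\psi(\xi)=-\xi_i\,c_i(\xi),\qquad 1\le i\le d,
\end{equation}
with smooth functions $c_i$. We call $c_i(0)$ the $i$th \emph{focus} of the beam.

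\begin{lem}\label{lem:beam}
Let $u$ be a beam, let $x_0$ range over a bounded interval, and fix $c>0$.

(i) We have $(\Delta+\la^2)u=0$ and
\[
\|u(x_0,\cdot)\|_2=(2\pi)^{d/2}\|a\|_2,\qquad \|(\nabla-i\la e_0)u(x_0,\cdot)\|_2\lc\la|\theta|.
\]

(ii) Suppose that, for some $i$, the distance from $x_i/\theta_i$ to the interval $(x_0-c_i(0))[1,2]$ is at least $c$. Then $u$ and each of its derivatives are $O(\la^{-M}(1+|x'|)^{-M})$ at $x$, for every $M$.

(iii) If $x_0\ge c+\max_ic_i(0)$, then $|u(x)|\lc\Theta^{-1/2}$.
\end{lem}

\begin{proof}
Part (i) follows from $\xi_0^2+|\xi|^2=1$ and Plancherel's theorem. For (ii), condition \eqref{eq:adm} gives
\begin{equation}\label{eq:dphase}
\partial_{\om_i}(\la\Phi)=\la\theta_i^2\Big[\frac{x_i}{\theta_i}-\om_i\Big(\frac{x_0}{\xi_0}-c_i(\xi)\Big)\Big].
\end{equation}
The bracket has size $\gtrsim1+|x_i/\theta_i|$, and its $\om_i$ derivatives are bounded. Since $\la\theta_i^2$ is comparable to a positive power of $\la$, repeated integration by parts in $\om_i$ proves (ii). When $|x'|\ge1$ we use an index for which $|x_i|$ is largest.

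In (iii) the matrix $\Phi''_{\xi\xi}(x,0)=-\operatorname{diag}(x_0-c_i(0))$ is negative definite. If $\chi$ is a fixed cutoff to a small neighborhood of $0$, stationary phase gives $\la^{d/2}\int e^{i\la\Phi}\chi\,d\xi=O(1)$. The function $\Theta^{1/2}u$ is the convolution in $x'$ of this integral with a measure of total variation $\lc\|\widehat a\|_1\lc1$.
\end{proof}

Fix smooth functions $\chi_1,\chi_2$ on $\R$. We require that $\chi_1=1$ on $(-\infty,0]$ and $\chi_1=0$ on $[\frac12,\infty)$, and that $\chi_2=0$ on $(-\infty,-\frac52]$ and $\chi_2=1$ on $[-2,\infty)$. The next proposition is proved in \S\ref{sec:refl}.

\begin{prop}\label{prop:refl}
Let $u$ be a beam, $1\le i\le d$ and $c>c_i(0)$. Put
\[
O=\{x:\sgn(\theta_i)x_i>\tfrac12(x_0-c)^2\},\qquad \rho=\big(2(c-c_i(0))|\theta_i|\big)^{1/2}.
\]
There is a beam $\tilde u$ with the following properties.

(i) Its $i$th aperture is $-2\sgn(\theta_i)\rho$ and its $i$th focus is $c$. Its other apertures and foci are those of $u$.

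(ii) For
\[
u^\sharp=\chi_1\big(\tfrac{x_0-c}\rho\big)u+\chi_2\big(\tfrac{x_0-c}\rho\big)\tilde u,
\]
the function $(\Delta+\la^2)u^\sharp$ is negligible on $\R^n\setminus O$, and $Bu^\sharp$ is negligible as a function on $\partial O$.
\end{prop}

\section{Estimates at the inflection point}\label{sec:infl}

Fix $0<\eta\le1/100$ and set
\[
r=\la^{-1/5+\eta},\qquad h=(\la r^5)^{-1}=\la^{-5\eta},\qquad \vartheta=\la^{-1/2+\eta}.
\]
Let $u_0$ be the beam with $\psi=0$, aperture $(r^2,\vartheta,\dots,\vartheta)$, and a nonzero amplitude $a_1(\om_1)a_2(\om_2,\dots,\om_d)$ that does not depend on $\la$. All its foci are $0$. Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Define
\begin{align*}
Q&=\{-1\le s\le2r,\ 0\le y\le y_0,\ |z|\le1\},\\
Q_0&=Q\cap\{-\tfrac12\le s\le-\tfrac14\},\\
E_\la&=Q_0\cap\{y\le\la^{-2/3+9\eta},\ |z|\le\la^{-1/2+2\eta}\}.
\end{align*}
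Then
\begin{equation}\label{eq:measure}
|E_\la|\lc\la^{-\gamma+(2n+5)\eta}.
\end{equation}

\begin{prop}\label{prop:gallery}
There is a smooth function $v(s,y,z)$ on $\{y\ge0\}$ which vanishes for $s\ge2r$, satisfies $Bv=0$ at $y=0$, and has the following properties.

(i) $\|(\Delta+\la^2)(\chi(s/r)u_0+e^{i\la s}v)\|_{L^2(Q)}=o(\la)$.

(ii) In $L^2(Q)$ we have $v=O(1)$, $(y+|z|)v=o(1)$ and $\nabla v=o(\la)$.

(iii) $\|v\|_{L^2(Q_0\setminus E_\la)}=o(1)$.
\end{prop}

The function $v$ will be built from a solution of Popov's model equation \cite{Popov}. Let $D_\tau=-i\partial_\tau$ and
\[
H=-\tfrac12h^2\partial_Y^2+\tau Y,\qquad Y>0 .
\]
The solvability of this model was studied in \cite{BabichSmyshlyaev}, and the rate $\tau^{-1/3}$ below is the known width of its Airy modes. We need bounds that are uniform in $h$, for both boundary conditions, so we include a proof. Here $\|\cdot\|$ is the norm of $L^2((0,\infty),dY)$.

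\begin{lem}\label{lem:model}
Let $0<h\le1$. Let $F$ be smooth and supported in a compact subset of $[-2,-1]\times(0,9)$, with $\|(hD_\tau)^lF(\tau)\|\le A$ for $0\le l\le2$. There is a solution $\phi\in C^\infty(\R;\mathcal S([0,\infty)))$ of
\[
(hD_\tau-H)\phi=hF,\qquad B\phi=0\ \text{ at }Y=0,\qquad \phi=0\ \text{ for }\tau\le-2 .
\]
It satisfies $\|\phi(\tau)\|\le\|F\|_{L^2(d\tau dY)}$ and, with absolute constants,
\begin{gather}
\|Y^j(hD_\tau)^l\phi(\tau)\|\lc A(1+|\tau|)^l,\qquad j+l\le2,\label{eq:m1}\\
\|h\partial_Y\phi(\tau)\|\lc A(1+|\tau|)^{1/2},\label{eq:m2}\\
\|Y^{1/2}\phi(\tau)\|^2\lc A^2\tau^{-1/3},\qquad\tau\ge1.\label{eq:m3}
\end{gather}
\end{lem}

\begin{proof}[Proof that Lemma \ref{lem:model} implies Proposition \ref{prop:gallery}]
We first compute the error caused by cutting off $u_0$. It is supported in $Q_1=Q\cap\{s\ge r\}$. There $x_0=s+O(r^2)$, $\nabla s=e_0+O(r)$ and $\Delta(\chi(s/r))=O(r^{-2})$. Lemma \ref{lem:beam} (i) therefore gives
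\begin{equation}\label{eq:comm}
(\Delta+\la^2)(\chi(s/r)u_0)=2i\la r^{-1}\chi'(s/r)u_0+O_{L^2(Q)}(\la r^{1/2}+r^{-3/2}).
\end{equation}
Introduce
\begin{align*}
u^\flat(x_0,x_1)&=\la^{1/2}r^{-1}\int e^{i\la(x_0\sqrt{1-\xi_1^2}+x_1\xi_1)}a_1(\xi_1/r^2)\,d\xi_1,\\
w(s,z)&=(\la/\vartheta)^{(d-1)/2}\int e^{i\la(z\cdot\zeta-s|\zeta|^2/2)}a_2(\zeta/\vartheta)\,d\zeta .
\end{align*}
Then $(2i\la\partial_s+\Delta_z)w=0$. By Plancherel's theorem, $\|u^\flat(x_0,\cdot)\|_2\lc1$ and, for $|s|\le1$,
\begin{equation}\label{eq:w}
\|(\la^{-1}\partial_s)^lw\|_{L^2_z}\lc\vartheta^{2l},\qquad \|zw\|_{L^2_z}+\|\la^{-1}\nabla_zw\|_{L^2_z}\lc\vartheta .
\end{equation}

For $|x_0|\le3r$, the exponents in the integrals for $u_0$ and for $u^\flat w(x_0,z)$ differ by $O(\la r|\xi|^2|\zeta|^2)=O(r^5\la^{2\eta})$. On $Q_1$ we also have $\|w(x_0,\cdot)-w(s,\cdot)\|_2\lc r^2\la^{2\eta}$. Hence
\begin{equation}\label{eq:product}
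\|u_0-u^\flat w(s,z)\|_{L^2(Q_1)}\lc r^{5/2}\la^{2\eta}=o(r).
\end{equation}

For $u_0$ the derivative \eqref{eq:dphase} with $i=1$ is $\la r^4x_0[x_1/(r^2x_0)-\om_1/\xi_0]$. The same formula, with $\zeta=0$, holds for $u^\flat$. Since $\la r^5=\la^{5\eta}$, integration by parts shows that
\begin{equation}\label{eq:wedge}
u_0,\ u^\flat\ \text{ are negligible where }\ \tfrac r2\le x_0\le1\ \text{ and }\ \frac{x_1}{r^2x_0}\notin[\tfrac12,3].
\end{equation}

Now rescale by $s=-r\tau$, $y=r^3Y$. By \eqref{eq:fermi} and \eqref{eq:wedge}, $u^\flat$ is negligible on $Q_1$ unless $\frac12\le Y\le8$. Choose $\chi_0\in C_c^\infty((0,9))$ equal to $1$ on $[\frac12,8]$, and set
\[
F(\tau,Y)=-i\chi'(-\tau)\chi_0(Y)\,r^{3/2}e^{-i\la s}u^\flat .
\]
The $L^2$ bound for $u^\flat$ gives $\|F\|_{L^2(d\tau dY)}\lc1$. Moreover
\begin{gather*}
r^{3/2}e^{-i\la s}u^\flat=h^{-1/2}\int e^{i\varphi/h}a_1(\om_1)\,d\om_1,\\
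\varphi=r^{-5}\big(x_0(1-r^4\om_1^2)^{1/2}+r^2x_1\om_1-s\big).
\end{gather*}
By \eqref{eq:fermi}, $\varphi$ is a smooth function of $(\tau,Y,\om_1,r)$ up to $r=0$. Thus Lemma \ref{lem:model} applies with $A\lc h^{-1/2}$. We define
\[
v=r^{-3/2}\phi(\tau,Y)\,w(s,z).
\]

In the coordinates $(s,y,z)$ we have $e^{-i\la s}(\Delta+\la^2)e^{i\la s}=\mathcal P+\mathcal R$, where
\begin{align*}
\mathcal P&=2i\la\partial_s+\partial_y^2+2\la^2sy+\Delta_z,\\
\mathcal R&=\la^2(1-J^{-2}-2sy)+2i\la(J^{-2}-1)\partial_s+J^{-2}\partial_s^2\\
&\qquad-yJ^{-3}(i\la+\partial_s)+sJ^{-1}\partial_y .
\end{align*}
The first three terms of $\mathcal P$ add up to $2\la^2r^4(hD_\tau-H)$. Hence
\[
e^{i\la s}\mathcal Pv=-2i\la r^{-1}\chi'(s/r)\chi_0(Y)\,u^\flat w .
\]
By \eqref{eq:product} and the choice of $\chi_0$, this cancels \eqref{eq:comm} up to $o(\la)$ in $L^2(Q)$.

On $Q$ we have $|\tau|\le r^{-1}$. Also $\la^{-1}\partial_s=-r^4h\partial_\tau$, $\la^{-1}\partial_y=r^2h\partial_Y$ and $\vartheta^2\le r^3$. So \eqref{eq:m1}, \eqref{eq:m2} and \eqref{eq:w} imply, for $j+l\le2$,
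\[
\|y^j(\la^{-1}\partial_s)^lv\|_{L^2(Q)}\lc Ar^{3(j+l)},\qquad \|\la^{-1}\partial_yv\|_{L^2(Q)}\lc Ar^{3/2}.
\]
Since $1-J^{-2}-2sy=O(y^2)$ and $J^{-2}-1=O(y)$, we obtain
\[
\|\mathcal Rv\|_{L^2(Q)}\lc A(\la^2r^6+\la r^{3/2})\lc\la h^{-3/2}r=o(\la).
\]
This proves (i). The same bounds, with \eqref{eq:w} and $\|\phi(\tau)\|\lc1$, prove (ii).

On $Q_0$ we have $\tau\approx r^{-1}$, so \eqref{eq:m3} gives
\[
\int_{Q_0}y|v|^2\,dx\lc h^{-1}r^{10/3}=\la^{-2/3+25\eta/3}.
\]
Also $\|zv\|_{L^2(Q)}\lc\la^{-1/2+\eta}$. Chebyshev's inequality now yields (iii).
\end{proof}

\subsection*{Proof of Lemma \ref{lem:model}}
Write $\phi_l=(hD_\tau)^l\phi$ and $F_l=(hD_\tau)^lF$. Each $\phi_l$ satisfies the boundary condition and
\begin{equation}\label{eq:phil}
(hD_\tau-H)\phi_l=-ihlY\phi_{l-1}+hF_l .
\end{equation}

\emph{Existence and bounded times.} We first work on $0<Y<R$, where $R\ge9$, with a Dirichlet condition at $R$. There $H$ is the sum of a fixed self-adjoint operator and the bounded operator $\tau Y$. Duhamel's formula gives a solution vanishing for $\tau\le-2$. Taking difference quotients in $\tau$ shows that it is smooth in $\tau$, with values in the domain of that operator.

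Let $\varpi=1+Y$. Pairing \eqref{eq:phil} with $\varpi^{2j}\phi_l$ and taking imaginary parts gives
\[
\tfrac d{d\tau}\|\varpi^j\phi_l\|\le j\|\varpi^{j-1}h\partial_Y\phi_l\|+l\|\varpi^jY\phi_{l-1}\|+\|\varpi^jF_l\|.
\]
For $j\ge1$, an integration by parts gives
\[
\|\varpi^{j-1}h\partial_Y\phi_l\|\lc_j\|\varpi^{j-1}h^2\partial_Y^2\phi_l\|+\|\varpi^{j-1}\phi_l\|,
\]
and by \eqref{eq:phil},
\[
\tfrac12h^2\partial_Y^2\phi_l=\tau Y\phi_l-\phi_{l+1}-ihlY\phi_{l-1}+hF_l .
\]
It follows that $\mathcal N_M=\sum_{j+l\le M}\|\varpi^j\phi_l\|$ satisfies
\[
\mathcal N_M'\le C_M\Big((1+|\tau|)\mathcal N_M+\sum_{l\le M}\|F_l\|\Big),
\]
with $C_M$ independent of $R$ and $h$. Gronwall's inequality bounds every $\mathcal N_M$ on bounded time intervals. For fixed $h$, the equation then bounds all weighted $Y$ derivatives. Letting $R\to\infty$ along a subsequence produces $\phi$.

The case $j=l=0$ gives $\|\phi\|\le\|F\|_{L^2(d\tau dY)}\le A$. The case $M=2$ gives \eqref{eq:m1} and \eqref{eq:m2} for $\tau\le1$.

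\emph{Large times.} Let $\tau\ge1$. For any $f\in\mathcal S([0,\infty))$,
\[
\|Hf\|^2=\tfrac14\|h^2f''\|^2+\tau^2\|Yf\|^2+\tau\|Y^{1/2}hf'\|^2-\tfrac12\tau h^2|f(0)|^2 .
\]
Using $|f(0)|^2\lc\|f\|^{3/2}\|f''\|^{1/2}$ and Young's inequality, we deduce that
\begin{equation}\label{eq:ell}
\|Yf\|\le\tau^{-1}\|Hf\|+C\tau^{-1/3}\|f\|.
\end{equation}
Since $H\phi=\phi_1$,
\[
\tfrac d{d\tau}\|\phi_1\|\le\|Y\phi\|\le\tau^{-1}\|\phi_1\|+CA\tau^{-1/3}.
\]
Thus $(\tau^{-1}\|\phi_1\|)'\le CA\tau^{-4/3}$, which gives $\|\phi_1\|\lc A\tau$ and $\|Y\phi\|\lc A$. Next, $H\phi_1=\phi_2+ihY\phi$, so
\[
\tfrac d{d\tau}\|\phi_2\|\le2\|Y\phi_1\|\le2\tau^{-1}\|\phi_2\|+CA\tau^{2/3}.
\]
In the same way we get $\|\phi_2\|\lc A\tau^2$ and $\|Y\phi_1\|\lc A\tau$. The inequality $\frac12\|h\partial_Y\phi\|^2\le\langle H\phi,\phi\rangle\lc A^2\tau$ proves \eqref{eq:m2}. Finally, \eqref{eq:ell} and the identity $H(Y\phi)=Y\phi_1-h^2\partial_Y\phi$ give $\|Y^2\phi\|\lc A$. This completes the proof of \eqref{eq:m1}.

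\emph{Concentration at the boundary.} For $\tau\ge1$ put
\[
\mathcal E=\langle H\phi,\phi\rangle,\qquad \mathcal M=\|Y^{1/2}\phi\|^2,\qquad \mathcal V=h\operatorname{Im}\langle\partial_Y\phi,Y\phi\rangle .
\]
Then $\mathcal E=\frac12\|h\partial_Y\phi\|^2+\tau\mathcal M$ and $\mathcal E'=\mathcal M$. Integration by parts gives the virial identity
\[
\mathcal V'=-\operatorname{Re}\langle H\phi,\phi+2Y\partial_Y\phi\rangle=3\tau\mathcal M-2\mathcal E,
\]
with no boundary terms for either boundary condition. Consequently
\[
(\tau^{-2/3}\mathcal E)'=\tfrac13\tau^{-5/3}\mathcal V'.
\]
By \eqref{eq:m1} and \eqref{eq:m2} we have $|\mathcal V|\lc A^2\tau^{1/2}$. Integrating by parts in $\tau$, we find that $\tau^{-2/3}\mathcal E\lc A^2$. Since $\tau\mathcal M\le\mathcal E$, this proves \eqref{eq:m3}. \qed

\section{Proof of Proposition \ref{prop:refl}}\label{sec:refl}

The class of beams is preserved by translations in $x_0$, and by permutations and sign changes of $x_1,\dots,x_d$. We may therefore assume that $i=1$, $c=0$ and $\theta_1>0$. Put $\mu=-c_1(0)>0$, so that $\rho^2=2\mu\theta_1$. The points of $\partial O$ are $(t,t^2/2,z)$. We write $X=x_0/\rho$ and $\om=(\om_1,\om')$.

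The incoming direction, as a function of the reflected one, has a fold at the tangent rays. The reflected beam lies at distance about $\rho$ from this fold, and $\la\rho^3\gtrsim\la^{1/4}$. As with the dyadic pieces in \cite{PhongStein}, the phase is nondegenerate after rescaling. We apply stationary phase only in $\xi_1$ and treat $\zeta$ as a parameter, so no relation between the different apertures is needed.

\subsection{The reflected phase}
On $\partial O$ we have $\Phi=z\cdot\zeta+\Psi(t,\xi)$, where
\[
\Psi(t,\xi)=t\xi_0+\tfrac12t^2\xi_1-\psi(\xi),\qquad \partial_{\xi_1}\Psi=\tfrac12t^2-\xi_1\big(t/\xi_0-c_1(\xi)\big).
\]
Since $\mu\ne0$, for small $(t,\zeta)$ there is a unique small critical point $\xi_1=\Xi(t,\zeta)$. It is smooth and $O(t^2)$. Let $S(t,\zeta)$ be the critical value, and put $\Xi_0=(1-\Xi^2-|\zeta|^2)^{1/2}$. Then $\partial_tS=\Xi_0+t\Xi$.

Let $(\tilde\Xi_0,\tilde\Xi)$ be the mirror image of $(\Xi_0,\Xi)$ in the line spanned by $(1,t)$. Thus
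\begin{gather}
\tilde\Xi_0=(1-\tilde\Xi^2-|\zeta|^2)^{1/2},\qquad \tilde\Xi_0+t\tilde\Xi=\partial_tS,\label{eq:mirror}\\
\tilde\Xi=\Xi+\frac{2(t\Xi_0-\Xi)}{1+t^2}=t\big(2+O(|t|+|\zeta|)\big).\notag
\end{gather}
The equation $\tilde\Xi(t,\zeta)=\xi_1$ has a smooth solution $t=T(\xi)=\xi_1(\frac12+O(|\xi|))$. Here and in the next two displays, the $O$ terms are smooth functions. Define
\[
\tilde\psi(\xi)=T\xi_0+\tfrac12T^2\xi_1-S(T,\zeta).
\]
By \eqref{eq:mirror}, the right side is stationary with respect to $T$. Hence
\begin{equation}\label{eq:newphase}
\begin{aligned}
\partial_1\tilde\psi&=-T\xi_1/\xi_0+\tfrac12T^2=-\xi_1^2\big(\tfrac38+O(|\xi|)\big),\\
\partial_j\tilde\psi&=-\xi_j\big(c_j(\Xi,\zeta)+T/\xi_0-T/\Xi_0\big),\qquad j\ge2,
\end{aligned}
\end{equation}
where $\Xi$ and $\Xi_0$ are evaluated at $(T,\zeta)$. So $\tilde\psi$ satisfies \eqref{eq:adm}, with the foci claimed in (i).

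Define $\tilde\Phi$ and $\tilde\Psi$ using $\tilde\psi$ in place of $\psi$. By construction, $\xi_1=\tilde\Xi(t,\zeta)$ is a critical point of $\tilde\Psi$, and the critical value is again $S(t,\zeta)$. We let $\tilde u$ be the beam with phase $\tilde\Phi$, aperture $(-2\rho,\theta_2,\dots,\theta_d)$, and an amplitude $\tilde a$ to be determined. It will be supported in a fixed compact subset of $(1,\sqrt2)\times(1,2)^{d-1}$.

For the rest of this section, $o(1)$ denotes functions of $(X,\om)$ that tend to zero in $C^\infty$ on compact sets. Substituting $\xi_1=-2\rho\om_1$ in \eqref{eq:newphase}, we find
\begin{equation}\label{eq:dnew}
\partial_{\om_1}(\la\tilde\Phi)=-\la\rho^3\big[2\rho^{-2}x_1+4X(\om_1+o(1))+3\om_1^2+o(1)\big].
\end{equation}
In this formula both error terms are independent of $x$.

\subsection{The reflected amplitude}
We match boundary data on the part of $\partial O$ where $-\frac52\le X\le\frac12$. Let $b=1$ in the Dirichlet case, and $b=\rho^{-1}(t\xi_0-\xi_1)$ in the Neumann case. Up to a common factor of polynomial size, $Bu$ and $B\tilde u$ equal $\int e^{i\la(z\cdot\zeta+S)}I\,d\zeta$ and $\int e^{i\la(z\cdot\zeta+S)}\tilde I\,d\zeta$, where
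\begin{align*}
I(X,\om')&=(2\mu\la\theta_1^2)^{1/2}\int e^{i\la(\Psi-S)}\,b\,a(\om)\,d\om_1,&&\xi_1=\theta_1\om_1,\\
\tilde I(X,\om')&=(2\la\rho^3)^{1/2}\int e^{i\la(\tilde\Psi-S)}\,b\,\tilde a(\om)\,d\om_1,&&\xi_1=-2\rho\om_1 .
\end{align*}
In both integrals $b$ is bounded in $C^\infty$ as a function of $(X,\om)$. By \eqref{eq:dphase} and \eqref{eq:dnew},
\begin{align*}
\partial_{\om_1}(\la\Psi)&=\mu\la\theta_1^2\,[X^2-\om_1+o(1)],\\
\partial_{\om_1}(\la\tilde\Psi)&=-\la\rho^3\,[(X+\om_1)(X+3\om_1)+o(1)].
\end{align*}
The large parameters $\la\theta_1^2$ and $\la\rho^3$ are comparable to positive powers of $\la$, and each integral is normalized by the square root of its parameter. We apply the stationary phase expansion \cite[Theorem 7.7.5]{Hormander}, which is uniform for these families of phases.

The first phase has the nondegenerate critical point $\om_1=X^2+o(1)$, with critical value zero. Summing the expansion asymptotically gives $I=I_0+O(\la^{-M})$ for all $M$. Here $I_0$ is bounded in $C^\infty$ and supported in a fixed compact subset of $(-\sqrt2,-1)\times(1,2)^{d-1}$.

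In the second integral $X+3\om_1\ge\frac12$. The only possible critical point is therefore
\[
\om_1=Z(X,\om'):=-\tilde\Xi/(2\rho)=-X+o(1).
\]
It is nondegenerate, and its critical value is also zero. Hence
\[
\tilde I(X,\om')\sim\sum_{j\ge0}(\la\rho^3)^{-j}(L_j\tilde a)(Z(X,\om'),\om'),
\]
where the $L_j$ are differential operators with coefficients bounded in $C^\infty$. The operator $L_0$ is multiplication by a function bounded away from zero. In the Neumann case this uses that $b=X+2\om_1+o(1)$, which equals $\om_1+o(1)$ at the critical point.

Define $\tilde a_0$ by $(L_0\tilde a_0)(Z(X,\om'),\om')=-I_0(X,\om')$, and then define $\tilde a_j$ recursively by
\[
L_0\tilde a_j=-\sum_{l=1}^jL_l\tilde a_{j-l}.
\]
Each $\tilde a_j$ is bounded in $C^\infty$, and all are supported in one compact subset of $(1,\sqrt2)\times(1,2)^{d-1}$. Let $\tilde a$ be an asymptotic sum of $\sum_j(\la\rho^3)^{-j}\tilde a_j$.

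Then $B(u+\tilde u)=O(\la^{-M})$ for all $M$ when $-\frac52\le X\le\frac12$. Each derivative of this function in $(X,z)$ is bounded by a power of $\la$. By interpolation between derivatives, it is negligible.

\subsection{The cutoffs}
It remains to check that each beam is negligible where it is cut off, and on the rest of $\partial O$ where it is retained. There are four regions.

\begin{itemize}
\item[(a)] If $x\notin O$ and $0\le X\le\frac12$, then $x_1/\theta_1\le\mu/4$. So $u$ is negligible by Lemma \ref{lem:beam} (ii).
\item[(b)] If $x\in\partial O$ and $X\le-\frac52$, then $x_1/\theta_1\ge6\mu$ and $x_0-c_1(0)\le\mu$. So $u$ is negligible for the same reason.
\item[(c)] If $x\notin O$ and $-\frac52\le X\le-2$, then the bracket in \eqref{eq:dnew} is at most $(X+\om_1)(X+3\om_1)+o(1)\le-\frac14$. Integration by parts in $\om_1$ shows that $\tilde u$ is negligible.
\item[(d)] If $x\in\partial O$ and $X\ge\frac12$, then that bracket is $\gtrsim1+X$ and its $\om_1$ derivatives are $O(1+X)$. Again $\tilde u$ is negligible.
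\end{itemize}

Both beams solve the Helmholtz equation, so (a) and (c) show that $(\Delta+\la^2)u^\sharp$ is negligible outside $O$. They also show that $Bu^\sharp-B(u+\tilde u)$ is negligible for $-\frac52\le X\le\frac12$. The rest of $\partial O$ is covered by (b) and (d). \qed

\section{Necessary conditions}\label{sec:nec}

Let $\Omega$ be the domain of \S\ref{sec:domain}. It depends on $k$, but not on $\eta$ or $\la$. Put
\[
P=\frac{L-\la^2}{2\la},\qquad m(\tau)=\int e^{it\tau}\beta(t)\,dt,
\]
where $\beta\in C_c^\infty((N+\frac78,N+1))$ is nonnegative and not identically zero. Both theorems will follow from the next estimate.

\begin{prop}\label{prop:lower}
Let $m_\la$ be uniformly bounded Borel functions on $\R$ which converge to $m$ locally uniformly. Then for $2\le p\le\infty$ and large $\la$,
\[
\|m_\la(P)\|_{L^p\to L^p}\gtrsim\la^{(\gamma-n2^{-k}-(2n+5)\eta)\kappa(p)}.
\]
\end{prop}

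\subsection{A wave along $\cC$}
Starting with the beam $u_0$ of \S\ref{sec:infl}, we define $u_1,\dots,u_N$. For $j=ld+i$, let $u_j$ be the beam obtained from $u_{j-1}$ by Proposition \ref{prop:refl}, with index $i$ and $c=j$. By induction, the foci of $u_{j-1}$ are at most $j-1$ and its $i$th aperture has sign $(-1)^l$. So the proposition applies, and its obstacle is $O_j$. Each exponent $\alpha_i$ is halved $k$ times, and hence
\begin{equation}\label{eq:wide}
\Theta\gtrsim\la^{-n2^{-k}}\qquad\text{for the beam }u_N .
\end{equation}

Let $\mathcal I=(-\frac34,N+\frac34)$ and $\Omega_{\mathcal I}=\{x\in\Omega\cap V:\ell(x)\in\mathcal I\}$. On $\Omega_{\mathcal I}$ define
\[
U=\begin{cases}
\chi(s/r)u_0+e^{i\la s}v,& x_0\le\frac12,\\
u_{j-1}^\sharp,& |x_0-j|\le\frac12,\quad 1\le j\le N,\\
u_N,& x_0\ge N+\frac12 .
\end{cases}
\]
The first expression means $u_0$ when $x_0\ge3r$. The definitions agree near the dividing hyperplanes. By Propositions \ref{prop:refl} and \ref{prop:gallery}, and by \eqref{eq:wedge}, $BU$ is negligible. These propositions and Lemma \ref{lem:beam} also give the first two of the following relations in $L^2(\Omega_{\mathcal I})$:
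\begin{equation}\label{eq:U}
U=O(1),\qquad(\Delta+\la^2)U=o(\la),\qquad\nabla\ell\cdot\nabla U=i\la U+o(\la).
\end{equation}
For the beams, the third relation follows from Lemma \ref{lem:beam} (i), (ii), because $\partial_0\ell=1+O(|x'|)$ for $x_0\ge0$ and the cutoffs have gradients $o(\la)$. For $e^{i\la s}v$ it follows from Proposition \ref{prop:gallery} (ii), because $\nabla\ell\cdot\nabla s=1+O(y+r^4)$ for $s\le2r$.

We make two harmless modifications. First take a fixed $\chi_*\in C_c^\infty(\R^d)$, equal to $1$ near $0$ and with sufficiently small support. Multiply the beams by $\chi_*(x')$ and multiply $v$ by $\chi_*(y,z)$. The beams change negligibly, and for $x_0\le3r$ the two cutoffs have the same effect on $u_0$ up to a negligible term. Since $\nabla(\chi_*(y,z))\cdot\nabla s=0$ and $\nabla v=o(\la)$, the relations \eqref{eq:U} persist. The boundary data remain negligible. Then subtract a negligible function with the same boundary data, so that $BU=0$.

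Now let $g\in C_c^\infty(\mathcal I)$. The function $g(\ell)U$, extended by zero, belongs to $C^2(\overline\Omega)$. By \S\ref{sec:ell} it satisfies the boundary condition, so it lies in the domain of $L$. From \eqref{eq:U} we get
\begin{equation}\label{eq:gen}
\|P(g(\ell)U)+ig'(\ell)U\|_2=o(1)\|g\|_{C^2}.
\end{equation}
Since $e^{itP}$ is unitary, Duhamel's formula gives
\begin{equation}\label{eq:transport}
\|e^{itP}(g(\ell)U)-g(\ell+t)U\|_2=o(1),
\end{equation}
uniformly over all $t$ for which $g(\cdot+t)$ is supported in $\mathcal I$.

\subsection{Proof of Proposition \ref{prop:lower}}
Choose a nonnegative, nonzero $g\in C_c^\infty((N+\frac12,N+\frac58))$, and put $f=g(\ell)U$. Then $\|f\|_2\lc1$. By Lemma \ref{lem:beam} (iii) for $u_N$, we have $\|f\|_\infty\lc\Theta^{-1/2}$. Thus \eqref{eq:wide} gives
\begin{equation}\label{eq:input}
\|f\|_p\lc\la^{n2^{-k}\kappa(p)}.
\end{equation}

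By \eqref{eq:gen} we have $\|Pf\|_2\lc1$. The spectral theorem then shows that
\[
\|(m_\la-m)(P)f\|_2\lc\sup_\tau\frac{|m_\la(\tau)-m(\tau)|}{1+|\tau|}=o(1).
\]
Integrating \eqref{eq:transport} against $\beta$, we obtain
\[
m_\la(P)f=g_1(\ell)U+o_{L^2}(1),\qquad g_1=\int\beta(t)g(\cdot+t)\,dt .
\]
The function $g_1$ is nonzero and supported in $(-\frac12,-\frac14)$.

To bound $g_1(\ell)U$ from below, we use \eqref{eq:transport} and unitarity once more:
\[
\|g_1(\ell)U\|_2=\|g_1(\ell-\tfrac34)U\|_2+o(1).
\]
The function on the right is supported where $\frac14<\ell<\frac12$. There $U-u_0$ is negligible and $\ell=x_0+O(|x'|)$. By Lemma \ref{lem:beam} (i), (ii), its norm tends to $(2\pi)^{d/2}\|a_1\|_2\|a_2\|_2\|g_1\|_2>0$.

By Proposition \ref{prop:gallery} (iii), $g_1(\ell)U$ has norm $o(1)$ outside $E_\la$. H\"older's inequality therefore gives
\[
1\lc\|m_\la(P)f\|_{L^2(E_\la)}\le|E_\la|^{\kappa(p)}\|m_\la(P)f\|_p .
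\]
Together with \eqref{eq:measure} and \eqref{eq:input}, this proves the proposition. \qed

\subsection{Proof of Theorem \ref{thm:main} (ii)}
Choose $k$ with $n2^{-k}<\eps$, and suppose that \eqref{eq:BR} holds for some $\delta\ge0$. By duality we may assume that $p\ge2$. The Fourier transform of $u_+^\delta$ is a nonzero multiple of $|t|^{-\delta-1}$ on each open half-line. Hence, for a suitable constant $C_\delta$, the Schwartz function $q(u)=C_\delta\int e^{itu}t^{\delta+1}\beta(t)\,dt$ satisfies
\[
m(\tau)=\int q(u)(u-\tau)_+^\delta\,du .
\]
If $R^2=\la^2+2\la u>0$, then $(u-P)_+^\delta=(R^2/2\la)^\delta S_R^\delta$. If $\la^2+2\la u<0$, this operator vanishes. Therefore
\[
\|m(P)\|_{L^p\to L^p}\lc\int|q(u)|(\la+|u|)^\delta\,du\lc\la^\delta .
\]
Apply Proposition \ref{prop:lower} with $m_\la=m$, and let $\eta\to0$. This gives $\delta\ge(\gamma-n2^{-k})\kappa(p)$. Since $\delta\ge\delta(p)$ is necessary on every domain, we conclude that $\delta\ge\sigma(p)-\eps$. \qed

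\subsection{Proof of Theorem \ref{thm:wave}}
Keep the same $k$ and put $T_0=N+1$. Dilating a domain does not affect \eqref{eq:BR}, so Theorem \ref{thm:main} (ii) also holds for $T_0^{-1}\Omega$. Suppose that \eqref{eq:LS} holds on $T_0^{-1}\Omega$. After rescaling, it implies that the operator
\[
2(T_0\la)^\nu\int\beta(t)e^{-it\la}\cos(t\sqrt L)(1+T_0^2L)^{-\nu/2}\,dt
\]
has norm $O(\la^\nu)$ on $L^p(\Omega)$. This operator is $m_\la(P)$, where
\[
m_\la(\tau)=\frac{(T_0\la)^\nu}{(1+T_0^2R^2)^{\nu/2}}\big(m(R-\la)+m(-R-\la)\big),\qquad R=\sqrt{\la^2+2\la\tau},
\]
for $\tau\ge-\la/2$, and $m_\la=0$ otherwise. These functions are uniformly bounded because $m$ is a Schwartz function. They converge to $m$ locally uniformly because $R-\la\to\tau$. Proposition \ref{prop:lower}, with $\eta\to0$, gives $\nu\ge(\gamma-n2^{-k})\kappa(p)$. \qed

\end{document}
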